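\documentclass{amsart}
\usepackage{amssymb,bm}
\usepackage{hyperref}

\title[Mahler functions attached to rational maps]{Mahler functions attached to rational maps and algebraic relations between their values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\overline{\mathbb{Q}}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\z}{\bm{z}}
\newcommand{\al}{\bm{\alpha}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cR}{\mathcal{R}}
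\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\tr}{\operatorname{tr.deg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\begin{abstract}
We extend the lifting theorem of Mahler's method in several variables from monomial transformations to rational maps with a superattracting fixed point. The linear system is arbitrary. The orbit of the algebraic point must be Zariski dense and approach the fixed point at a rate comparable to its height, and we show that this rate cannot be weakened by any power. A geometric criterion ensures that the lifted relations have polynomial coefficients. It covers the monomial maps of Brechler's lifting theorem and all H\'enon maps. The lifting theorem is deduced from a Galois-theoretic statement which needs no fixed point, no density and no power series. Both hold at every place of every global field. Finally we give an application to series formed with nonlinear recurrent sequences.
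\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f_1,\ldots,f_m$ be power series in $\z=(z_1,\ldots,z_n)$ with algebraic coefficients, and let $\al$ be an algebraic point at which they can be evaluated. One hopes that every algebraic relation between the numbers $f_i(\al)$ is the specialization of a relation between the functions. A result of this kind is called a lifting theorem. Mahler's method provides one when the functions are related by a linear difference system attached to a monomial map. In this paper, the monomial map is replaced by a general rational map.

Let $\varphi\in\A(\z)^n$ be a rational self-map of affine $n$-space. A \emph{$\varphi$-Mahler system} is an equation
\begin{equation}\label{eq:sys}
f(\z)=A(\z)f(\varphi(\z)),\qquad A\in\GL_m(\A(\z)),
\end{equation}
where $f$ is a column vector. If $\varphi$ is defined at $\bm 0$ and fixes it, the coordinates of a solution $f\in\A[[\z]]^m$ are called \emph{$M_\varphi$-functions}. For $\al\in\A^n$, we put
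$$\al_k=\varphi^k(\al),\qquad A_k=A(\al_0)A(\al_1)\cdots A(\al_{k-1}),$$
and we call $\al$ \emph{regular} if $\varphi$, $A$ and $A^{-1}$ are defined at every $\al_k$. We write $h$ for the logarithmic Weil height and $\|\cdot\|$ for the maximum norm.

\begin{defi}\label{defi:admi}
The pair $(\varphi,\al)$ is \emph{admissible} if the orbit $(\al_k)$ is well defined and the following conditions hold.
\begin{enumerate}
\item The map $\varphi$ is defined at $\bm 0$ and fixes it, and its Jacobian matrix at $\bm 0$ is nilpotent.
\item We have $\al_k\to\bm 0$ and $h(\al_k)=O(-\log\|\al_k\|)$ as $k\to\infty$.
\item The orbit is Zariski dense in $\Aff^n$.
\end{enumerate}
\end{defi}

For example, if $\varphi$ is any homogeneous polynomial map of degree $d\ge2$, then every algebraic point close to $\bm 0$ with a dense orbit is admissible, since $h(\al_k)=O(d^k)$ and $-\log\|\al_k\|\gg d^k$. For an admissible pair, power series solutions of \eqref{eq:sys} converge near $\bm 0$ (Proposition~\ref{prop:conv}). Iterating \eqref{eq:sys} then defines them near a regular $\al$, with $f(\al)=A_kf(\al_k)$ for large $k$.

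The monomial case goes back to Mahler \cite{Mah}. In one variable, Nishioka \cite{Nish} proved that functions and values have the same transcendence degree, and the lifting theorem is due to Philippon \cite{Phil} and to Adamczewski and Faverjon \cite{AF17}. Fernandes \cite{Fer} treated one variable in positive characteristic. In several variables, Adamczewski and Faverjon \cite{AF} lifted relations between values to relations whose coefficients are algebraic functions. Brechler \cite[Theorem~1.2]{Bre} then showed that polynomial coefficients always suffice, by proving that the functions involved are rational or transcendental. All these results, like the recent works \cite{AF26,NTT}, concern monomial maps.

Other maps have been studied in one variable by Becker \cite{Bec}, T\"opfer \cite{Top} and Zorin \cite{Zor}. If $\varphi$ has degree $d$ and vanishes to order $\delta\ge2$ at $0$, the known lower bounds for the transcendence degree depend on $\log d/\log\delta$. They give the analogue of Nishioka's theorem when $d=\delta$, and also when $\varphi$ is a polynomial with $d<\delta^2$ \cite{Zor}. We know of no earlier lifting theorem for non-monomial maps in several variables. Our main result is the following.

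\begin{theo}[Lifting theorem for rational maps]\label{thm:lift}
Let $f\in\A[[\z]]^m$ be a solution of \eqref{eq:sys}. Assume that $\al$ is regular and that $(\varphi,\al)$ is admissible.
\begin{enumerate}
\item We have $\tr_{\A}\A(f(\al))=\tr_{\A(\z)}\A(\z)(f(\z))$.
\item For every homogeneous $P\in\A[X_1,\ldots,X_m]$ with $P(f(\al))=0$, there is a polynomial $Q(\z,X)$, homogeneous in $X=(X_1,\ldots,X_m)$, whose coefficients are algebraic functions analytic at $\al$, such that
$$Q(\z,f(\z))=0\quad\text{and}\quad Q(\al,X)=P(X).$$
\item If $\A(\z)$ is algebraically closed in $\A(\z)(f(\z))$, then $Q$ can be taken in $\A[\z,X]$.
\end{enumerate}
\end{theo}

Nothing is assumed about $A$ at the origin. Inhomogeneous relations are covered by adding the coordinate $1$ to $f$. The hypothesis of (3) can be checked on the map $\varphi$ alone, by means of the following notion.

\begin{defi}
Let $\psi$ be a quasi-finite endomorphism of a smooth irreducible variety $U$, with critical locus $\Crit(\psi)$. A nonempty hypersurface $B\subset U$ is \emph{exceptional} if $B\subseteq\psi^{-1}(B)\subseteq B\cup\Crit(\psi)$.
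\end{defi}

\begin{theo}[Functional dichotomy]\label{thm:dic}
Let $\varphi$ be defined at $\bm 0$ and fix it. Assume that $\varphi$ is birationally conjugate to a quasi-finite endomorphism $\psi$ of a smooth irreducible variety $U$ with no exceptional hypersurface. Assume also that $U$ is simply connected, or that $U=\Gm^n$ and $\psi=\varphi$. Then $\A(\z)$ is algebraically closed in $\A(\z)(f(\z))$ for every solution $f\in\A[[\z]]^m$ of \eqref{eq:sys}. In particular, every $M_\varphi$-function is rational or transcendental.
\end{theo}

\begin{coro}\label{coro:ex}
In each of the following cases, $(\varphi,\al)$ is admissible, and Theorem~\ref{thm:lift} holds with $Q\in\A[\z,X]$ for every system for which $\al$ is regular.
\begin{enumerate}
\item The map $\varphi$ is monomial and $(\varphi,\al)$ is admissible in the sense of \cite{AF,Bre}.
\item The map $\varphi$ is a H\'enon map $(x,y)\mapsto(y,p(y)-ax)$, with $p\in\A[y]$, $\deg p\ge2$ and $a\in\A^*$, written in the coordinates $\z=(x/y,1/y)$. The point $\al$ is any algebraic point off the line $z_2=0$ whose orbit tends to $\bm0$.
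\end{enumerate}
\end{coro}

Case (1) is Brechler's lifting theorem. Our proof of it does not use \cite{AF} or \cite{Bre}. It is natural to ask whether the height condition in Definition~\ref{defi:admi}, or the hypothesis of Theorem~\ref{thm:lift}(3), can be removed. Both answers are negative.

\begin{prop}\label{prop:sharp}
For every $\varepsilon>0$, parts \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:lift} become false if the height condition is weakened to $h(\al_k)=O\big((-\log\|\al_k\|)^{1+\varepsilon}\big)$. Part \textup{(3)} is false without its hypothesis.
\end{prop}

The first counterexample has $n=2$. For $n=1$, the height condition amounts to $d=\delta$, and we prove nothing when $d>\delta$.

The fixed point, the density of the orbit and the power series themselves can all be dispensed with. Let $\al$ be regular for \eqref{eq:sys}. The Zariski closure $W\subseteq\Aff^n\times\GL_m$ of $\{(\al_k,A_k):k\ge k_0\}$ is independent of $k_0$ for large $k_0$. Let $\GL_m$ act by $g(x,Y)=(x,gY)$, and put
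$$G=\{g\in\GL_m: gW=W\}.$$
This algebraic group plays the role of the difference Galois group of the system along the orbit (compare \cite{vdPS}). We denote its identity component by $G^0$. Finally, a \emph{gauge} is a sequence $(\lambda_k)$ of positive reals such that $\lambda_{k+j}\ge c\,\theta_0^{\,j}\lambda_k$ for all $k,j\geq0$, with constants $c>0$ and $\theta_0>1$.

\begin{theo}[Galois form of the lifting theorem]\label{thm:gal}
Let $\varphi\in\A(\z)^n$ be arbitrary and let $\al$ be regular for \eqref{eq:sys}. Let $r\in\A(\z)^m$ be defined at every $\al_k$, and let $\xi\in\C^m$. Assume that, for some gauge $(\lambda_k)$,
$$h(\al_k)=O(\lambda_k)\quad\text{and}\quad\|\xi-A_k\,r(\al_k)\|=O(e^{-\lambda_k}).$$
Then every $P\in\A[X]$ which vanishes at $\xi$ vanishes on the orbit $G^0\xi$. In particular, $\tr_{\A}\A(\xi)\ge\dim G^0\xi$.
\end{theo}

The orbit $(\al_k)$ need not converge. The constant in $h(\al_k)=O(\lambda_k)$ is arbitrary, so the approximations to $\xi$ may be much too poor for Roth's theorem. Here is an application.

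\begin{coro}\label{coro:rec}
Let $(u_k)$ be a sequence of nonzero integers with $u_{k+n}=R(\al_k)$, where $\al_k=(u_k,\ldots,u_{k+n-1})$ and $R\in\Q(\z)$ is defined at every $\al_k$. Assume that $|u_{k+1}|\ge|u_k|^\theta>1$ for some $\theta>1$ and all large $k$. Then the numbers $\sum_k u_k^{-s}$, $s=1,2,\ldots$, are algebraically independent, unless a linear combination of these series telescopes. This means that there are $p,q\in\A[\z]$ and a nonzero $\ell\in\A[t]$ with $\ell(0)=0$ such that $q(\al_k)\neq0$ for infinitely many $k$ and
\begin{equation}\label{eq:tel}
q(\al_k)\sum_{j<k}\ell(1/u_j)=p(\al_k)\qquad\text{for all large }k.
\end{equation}
In particular, these numbers are algebraically independent for the sequence of Markov numbers $1,2,5,29,433,\ldots$ given by $u_{k+3}=3u_{k+1}u_{k+2}-u_k$.
\end{coro}

We prove Theorems~\ref{thm:lift} and~\ref{thm:gal} over all global fields, including those of positive characteristic, and at all places.

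Several ideas are borrowed. Studying the algebraic relations satisfied by the pairs $(\al_k,A_k)$, and using auxiliary polynomials in the entries of $A_k$, is the strategy of \cite{AF}. Passing from transcendence degrees to relations through the integrality of fibres follows \cite{Phil,AF17}. Lemma~\ref{lem:van} is a variant of Masser's vanishing argument \cite{Mas}. The field $\cR$ of Section~\ref{sec:main} is an asymptotic field in the sense of Robinson \cite{LR}, and its subfield $\cH$ is of the kind studied in \cite{GVF}. The new ingredient is Proposition~\ref{prop:key}, an algebraic disjointness statement in $\cR$. It uses only heights and degrees, which is why the shape of $\varphi$ plays no role.

\section{Definitions and basic properties of $M_\varphi$-functions}

\subsection{Basic definitions}
Let $\kk$ be an algebraic closure of $\Q$ or of $\mathbb F_p(t)$. We fix a nontrivial absolute value $|\cdot|$ on $\kk$ and denote the completion by $\CC$. Until the end of Section~\ref{sec:lift}, we work with $\kk$ and $\CC$ in place of $\A$ and $\C$. The letter $K$ denotes a subfield of $\kk$ which is finite over $\Q$ or $\mathbb F_p(t)$, and $\mm$ is the ideal $(z_1,\ldots,z_n)$. The height of a vector or matrix with entries $u_1,\ldots,u_s$ is $h(1:u_1:\cdots:u_s)$.

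We use two standard inequalities (see \cite[Chapter~1]{BG}). The first is Liouville's inequality
\begin{equation}\label{eq:liou}
\big|\log|u|\big|\le c_K\,h(u)\qquad(u\in K^*).
\end{equation}
The second states that, for a fixed polynomial $P$ over $\kk$,
\begin{equation}\label{eq:pol}
h(P(u_1,\ldots,u_s))\le\sum_{i=1}^s(\deg_{X_i}P)\,h(u_i)+O_P(1).
\end{equation}
Moreover $h(1/u)=h(u)$, and $h(YY')\le h(Y)+h(Y')+\log m$ for $m\times m$ matrices. Hence, at a regular point,
\begin{equation}\label{eq:hA}
h(\al_{k+1})=O(1+h(\al_k)),\qquad h(A_k^{\pm1})=O\Big(\sum_{i<k}(1+h(\al_i))\Big).
\end{equation}
A gauge tends to infinity, and it satisfies
\begin{equation}\label{eq:gauge}
\sum_{i\le k}\theta^{k-i}\lambda_i=O(\lambda_k)\qquad(1\le\theta<\theta_0).
\end{equation}

\begin{lem}\label{lem:gauge}
If $(\varphi,\al)$ is admissible, then $\varphi$ is dominant, the coordinates of $\varphi^n$ lie in $\mm^2$, and $\lambda_k=\max(1,-\log\|\al_k\|)$ is a gauge.
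\end{lem}

\begin{proof}
Every tail of the orbit is dense, so $\varphi$ is dominant and $\al_k\ne\bm0$. The Jacobian matrix of $\varphi^n$ at $\bm0$ is zero. Thus $\|\varphi(\z)\|=O(\|\z\|)$ and $\|\varphi^n(\z)\|=O(\|\z\|^2)$ near $\bm0$. For large $k$, this gives $\lambda_{k+1}\ge\frac12\lambda_k$ and $\lambda_{k+n}\ge\frac32\lambda_k$.
\end{proof}

\subsection{The group attached to an orbit}
We write $W_x\subseteq\GL_m$ for the fibre of $W$ over a point $x$.

\begin{lem}\label{lem:tors}
If $\al$ is regular, then $W_{\al_k}=GA_k$ for all large $k$.
\end{lem}

\begin{proof}
Take $k$ so large that $\{(\al_j,A_j):j\ge k\}$ is a dense subset of $W$. Clearly $GA_k\subseteq W_{\al_k}$. The map $\Psi(x,Y)=(\varphi(x),YA(x))$ is a morphism on the open set where $\varphi$, $A$ and $A^{-1}$ are defined. It sends $(\al_j,A_j)$ to $(\al_{j+1},A_{j+1})$, so it maps the part of $W$ lying in this open set into $W$. If $(\al_k,gA_k)\in W$, it follows that $(\al_j,gA_j)\in W$ for all $j\ge k$. Hence $gW\subseteq W$, and $gW=W$ by noetherianity.
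\end{proof}

\subsection{Coefficients and analyticity of $M_\varphi$-functions}
For monomial maps, the next result is in \cite[Section~3]{Bre}.

\begin{prop}\label{prop:conv}
Let $\varphi$ be dominant and satisfy condition \textup{(1)} of Definition~\ref{defi:admi}. Then every solution $f\in\kk[[\z]]^m$ of \eqref{eq:sys} has its coefficients in some field $K$, and converges near $\bm0$.
\end{prop}

\begin{proof}
After iterating the system, we may assume that the coordinates $\varphi_i$ of $\varphi$ lie in $\mm^2$. Write the system as $qf=B\,(f\circ\varphi)$, where $q\neq0$ is a polynomial, $B$ is a polynomial matrix, and $q,B,\varphi$ are defined over $K$.

A nonzero solution satisfies $\ord q+\ord f\ge2\ord f$, so its order is at most $\ord q$. Applying a $K$-linear form $\kk\to K$ to the coefficients of $f$ gives another solution. Therefore a form which kills the coefficients of degree at most $\ord q$ kills all of them. The coefficients thus span a finite-dimensional $K$-vector space, and they generate a finite extension of $K$.

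For the convergence, choose $\Q$-linearly independent $w_1,\ldots,w_n\in[1,\frac32]$ and give $\z^\nu$ the weight $w\cdot\nu$. For a series $g=\sum g_\nu\z^\nu$, let $g_{\le N}$ be its part of weight at most $N$, and put $\|g\|_\varepsilon=\sum|g_\nu|\varepsilon^{w\cdot\nu}$. For vectors and matrices, we add the norms of the entries. Let $q_0$ be the term of $q$ of least weight $N_0$. Since $\|\varphi_i\|_\varepsilon=O(\varepsilon^2)$, we can fix $\varepsilon>0$ such that
$$\|q-q_0\|_\varepsilon\le\tfrac12\|q_0\|_\varepsilon\quad\text{and}\quad\|\varphi_i\|_\varepsilon\le\tfrac12\varepsilon^{w_i}\quad(1\le i\le n).$$
Choose $M$ with $2^{-M}\|B\|_\varepsilon\le\frac14\|q_0\|_\varepsilon$. Write $f=r+g$, with $r$ polynomial and $g$ of order at least $M$. Then $qg=E+B\,(g\circ\varphi)$, where $\|E\|_\varepsilon<\infty$.

Compare the parts of weight at most $N+N_0$, for $N\ge3N_0$. Every term of $\z^\nu\circ\varphi$ has weight at least $2|\nu|\ge\frac43w\cdot\nu$, so only $g_{\le N}$ contributes on either side. We obtain
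$$\tfrac12\|q_0\|_\varepsilon\|g_{\le N}\|_\varepsilon\le\|E\|_\varepsilon+2^{-M}\|B\|_\varepsilon\|g_{\le N}\|_\varepsilon.$$
Hence $\|g_{\le N}\|_\varepsilon\le4\|E\|_\varepsilon/\|q_0\|_\varepsilon$ for all large $N$, and $g$ converges.
\end{proof}

\subsection{A vanishing lemma}

\begin{lem}\label{lem:van}
Let $(\varphi,\al)$ be admissible, and let $g\in K[[\z]]$ converge near $\bm0$. If $g(\al_k)=0$ for all large $k$, then $g=0$.
\end{lem}

\begin{proof}
Enlarge $K$ so that the orbit lies in $K^n$, and suppose that $g\neq0$. Then $K[[\z]]/((g)+\mm^M)$ has dimension $O(M^{n-1})$. Given an integer $\kappa$, we can therefore find $N\geq1$ and a nonzero $P\in K[\z]$ of degree at most $N$ such that $P\in(g)+\mm^{\kappa N}$. Write $P=gq+\rho$, with $q$ a polynomial and $\rho$ a convergent series of order at least $\kappa N$.

With $\lambda_k$ as in Lemma~\ref{lem:gauge}, we get $\log|P(\al_k)|\le-\kappa N\lambda_k+O(1)$. By \eqref{eq:pol}, we also have $h(P(\al_k))\le CN\lambda_k+O(1)$, where $C$ is independent of $\kappa$ and $N$. If $\kappa>c_KC$, then \eqref{eq:liou} forces $P(\al_k)=0$ for all large $k$. This contradicts the density of the orbit.
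\end{proof}

\section{Main arithmetic property of tame points}\label{sec:main}

In this section we fix a field $K$, a sequence of positive reals $\lambda_k\to\infty$, and a nonprincipal ultrafilter $\cU$ on $\N$.

\subsection{A valued field of sequences}
For a sequence $u=(u_k)$ in $\CC$, put
$$\omega(u)=\lim_{\cU}\frac{-\log|u_k|}{\lambda_k}\in[-\infty,+\infty].$$
The sequences with $\omega(u)>-\infty$ form a ring, in which those with $\omega(u)=+\infty$ form a maximal ideal. Let $\cR$ be the quotient field. Since $\lambda_k\to\infty$, the function $\omega$ is a non-archimedean valuation on $\cR$. Constant sequences embed $\CC$ in $\cR$, and $\omega$ is trivial on $\CC^*$.

Now consider the sequences $u$ in $K$ for which
$$\eta(u)=\lim_{\cU}\frac{h(u_k)}{\lambda_k}$$
is finite. By \eqref{eq:liou}, such a sequence either vanishes for $\cU$-almost all $k$, or satisfies $|\omega(u)|\le c_K\eta(u)$. The classes of these sequences thus form a subfield $\cH$ of $\cR$. Two such sequences have the same class only if they agree for $\cU$-almost all $k$, so $\eta$ is well defined on $\cH$. For $u\in\cH^*$, for $u_1,\ldots,u_s\in\cH$ and for any polynomial $P$ over $K$, we have
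\begin{equation}\label{eq:H}
|\omega(u)|\le c_K\,\eta(u),\qquad\eta(P(u_1,\ldots,u_s))\le\sum_{i=1}^s(\deg_{X_i}P)\,\eta(u_i).
\end{equation}
The coefficients of $P$ do not enter the second bound. For a vector, $\omega$ denotes the minimum and $\eta$ the maximum over the coordinates.

\subsection{Algebraic disjointness}
Let $x\in\cH^n$ and $F=K(x)$. An element of $F$ has \emph{degree at most $D$} if it equals $p(x)/q(x)$, where $p,q\in K[\z]$ have degree at most $D$ and $q(x)\neq0$.

\begin{defi}
A point $y\in\cR^m$ is \emph{tame over $F$} if there is a constant $C$ with the following property. For every integer $M\ge2$, there is $r_M\in F^m$, with coordinates of degree at most $M^C$, such that
$$\omega(y-r_M)\ge M\quad\text{and}\quad\eta(r_M)\le CM.$$
\end{defi}

\begin{prop}\label{prop:key}
Let $y$ be tame over $F$. If $u_1,\ldots,u_s\in\cH$ are algebraically independent over $F$, then they are algebraically independent over $F(y)$.
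\end{prop}

We first construct the spaces from which the coefficients of an auxiliary polynomial will be taken. Put
$$t_0=(x,r_2),\qquad t_j=r_{2^{j+1}}-r_{2^j}\quad(j\ge1).$$
Then $\omega(t_j)\ge2^j$ for $j\ge1$. For all $j$, we have $\eta(t_j)=O(2^j)$, and the coordinates of $t_j$ have degree $2^{O(j+1)}$. Give each coordinate of $t_j$ the weight $2^j$. For real $M\ge2$, let $V_M\subset F$ be the $K$-span of the monomials of weight at most $M$ in the coordinates of the $t_j$. For real $a$, let $\mathfrak n(a)$ be the $K$-vector space $\{u\in\cR:\omega(u)\ge a\}$.

\begin{lem}\label{lem:V}
There are constants $\varepsilon>0$ and $C_1$ with the following properties.
\begin{enumerate}
\item There are arbitrarily large $M$ such that $\dim V_{M^{1+\varepsilon}}\le M^{1/2}\dim V_M$.
\item If $p\in V_M$, if $b$ is a polynomial in $(x,y)$ over $K$ of degree at most $M$, and if $N\ge M$, then $pb\in V_N+\mathfrak n(N-C_1M)$.
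\item Fix $u_1,\ldots,u_s\in\cH$. If $E=\sum_{|\nu|\le M}p_\nu u^\nu$ with all $p_\nu\in V_M$, then $\eta(E)=O(M\log M)$, uniformly in the $p_\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The monomials which span $V_M$ involve $O(\log M)$ coordinates. Each has degree $M^{O(1)}$ and occurs with exponent at most $M$. Multiplication by a common denominator therefore embeds $V_M$ in the space of polynomials in $x$ of degree $M^{O(1)}$. So there is $\gamma>0$ with $\dim V_M\le M^\gamma$ for all $M\ge2$.

Put $\varepsilon=1/(4\gamma)$, and suppose that the inequality in (1) fails for all $M\ge M_0\geq2$. With $M_i=M_0^{(1+\varepsilon)^i}$, we get
$$\log\dim V_{M_i}\ge\frac12\sum_{l<i}\log M_l=2\gamma(\log M_i-\log M_0).$$
For large $i$, this contradicts $\dim V_{M_i}\le M_i^\gamma$.

(2) In $b$, replace $y$ by $r_{2^{J+1}}=r_2+t_1+\cdots+t_J$. If $J$ is large enough, this changes $pb$ by an element of $\mathfrak n(N)$. The new expression is a $K$-linear combination of monomials in the coordinates of the $t_j$, each of degree at most $2M$ in those of $t_0$. The monomials of weight at most $N$ lie in $V_N$. In any other monomial, the factors coming from $t_1,t_2,\ldots$ have total weight at least $N-2M$. Its valuation is then at least $N-2M-2M\max(0,-\omega(t_0))$.

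(3) We can write $E$ as a polynomial of degree at most $M$ in each $u_i$, and of degree at most $M/2^j$ in each coordinate of $t_j$. Only $O(\log M)$ indices $j$ occur, and by \eqref{eq:H} each contributes $O(M)$ to $\eta(E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that $S(u_1,\ldots,u_s)=0$, where $S$ is a nonzero polynomial in $U_1,\ldots,U_s$ with coefficients in the ring $K[x,y]$. Let $e\ge1$ be its total degree. Since $K$ is infinite, a $K$-linear change of the $u_i$ allows us to assume that the coefficient $a$ of $U_s^e$ is nonzero.

Let $D\geq1$ and $|\nu|\le D$. Division of $a^DU^\nu$ by $S$ with respect to $U_s$ takes at most $D$ steps and does not increase the total degree. It gives
\begin{equation}\label{eq:div}
a^Du^\nu=\sum_{|\kappa|\le D,\ \kappa_s<e}b_{\nu,\kappa}\,u^\kappa,
\end{equation}
where the $b_{\nu,\kappa}$ are polynomials in $(x,y)$ over $K$ of degree $O(D)$.

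Take a large $M$ as in Lemma~\ref{lem:V}(1), and put $N=M^{1+\varepsilon}$ and $D=\lfloor M^{3/4}\rfloor$. The $b_{\nu,\kappa}$ then have degree at most $M$. We look for $p_\nu\in V_M$, indexed by $|\nu|\le D$, such that
\begin{equation}\label{eq:cond}
\sum_\nu p_\nu b_{\nu,\kappa}\in\mathfrak n(N-C_1M)\qquad\text{for every }\kappa\text{ occurring in \eqref{eq:div}}.
\end{equation}
The space of families $(p_\nu)$ has dimension at least $(D^s/s!)\dim V_M$ over $K$. By Lemma~\ref{lem:V}(2), the number of independent linear conditions in \eqref{eq:cond} is at most
$$e(D+1)^{s-1}\dim V_N\le e(D+1)^{s-1}M^{1/2}\dim V_M.$$
As $D/M^{1/2}\to\infty$, there is a nonzero solution.

The element $E=\sum p_\nu u^\nu$ of $\cH$ is nonzero, because the $u_i$ are algebraically independent over $F$. By \eqref{eq:div} and \eqref{eq:cond},
$$\omega(E)\ge M^{1+\varepsilon}-C_1M-O(D).$$
On the other hand, \eqref{eq:H} and Lemma~\ref{lem:V}(3) give $\omega(E)=O(M\log M)$. These bounds are incompatible for large $M$.
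\end{proof}

\section{Proofs of Theorems~\ref{thm:gal}, \ref{thm:lift} and~\ref{thm:dic}}

\subsection{The Galois form}

\begin{proof}[Proof of Theorem~\ref{thm:gal}]
Let $P\in\kk[X]$ vanish at $\xi$, and let $W'$ be an irreducible component of $W$. Choose $K$ over which $\varphi,\al,A,r,P$ and $W'$ are defined. Put $\xi_k=A_kr(\al_k)$.

\emph{Choice of the scale and of the ultrafilter.}
Fix $1<\theta<\theta_0$. By \eqref{eq:gauge}, the sum $\sum_{i\le k}\theta^{k-i}(1+h(\al_i))$ is $O(\lambda_k)$. From now on, $\lambda_k$ denotes this sum. Using \eqref{eq:hA}, we find constants $\Theta$ and $c>0$ such that
$$\theta\le\frac{\lambda_{k+1}}{\lambda_k}\le\Theta,\qquad h(\al_k)+h(A_k^{\pm1})+h(\xi_k)=O(\lambda_k),\qquad\|\xi-\xi_k\|=O(e^{-c\lambda_k}).$$
Consider the sets $\{k\ge k_0:(\al_k,A_k)\in W'\setminus Z\}$, where $k_0\in\N$ and $Z\subsetneq W'$ is closed. Their finite intersections are nonempty, so there is an ultrafilter $\cU$ containing all of them. It is nonprincipal. We form the fields $\cH\subset\cR$ with these data.

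Let $x\in\cH^n$ and $Y\in\GL_m(\cH)$ be the classes of $(\al_k)$ and $(A_k)$. By the choice of $\cU$, the pair $(x,Y)$ is a generic point of $W'$ over $K$. Put $F=K(x)$ and $y=Y^{-1}\xi\in\cR^m$.

\emph{The point $y$ is tame over $F$.}
For $j\ge0$, let $\mu_j=\lim_\cU\lambda_{k+j}/\lambda_k$. Then $\mu_0=1$ and $\theta\le\mu_{j+1}/\mu_j\le\Theta$. Let $\xi^{(j)}\in\cH^m$ be the class of $(\xi_{k+j})_k$, and put $\rho_j=Y^{-1}\xi^{(j)}$. Since $\omega(\xi-\xi^{(j)})\ge c\mu_j$ and $\eta(\xi^{(j)})=O(\mu_j)$, we have
$$\omega(y-\rho_j)\ge c\mu_j-O(1)\quad\text{and}\quad\eta(\rho_j)=O(\mu_j),$$
with constants independent of $j$. Furthermore,
$$\rho_j=A(x)A(\varphi(x))\cdots A(\varphi^{j-1}(x))\,r(\varphi^j(x)).$$
The denominators of $\varphi$, $A$ and $r$ vanish at no point of the orbit. So $\rho_j\in F^m$, and its coordinates have degree at most $d^{j+1}$ for some constant $d$. Given $M\geq2$, take the least $j$ for which the above lower bound for $\omega(y-\rho_j)$ reaches $M$. Then $\mu_j=O(M)$ and $j=O(\log M)$, so we can take $r_M=\rho_j$.

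\emph{Conclusion.}
The matrix $Y$ is a generic point over $F$ of the fibre $W'_x$. Let $S\subseteq W'_x$ be the smallest subvariety defined over $F(y)$ which contains $Y$. Applying Proposition~\ref{prop:key} to a transcendence basis of $F(Y)$ over $F$, we get
$$\dim S=\tr_{F(y)}F(y,Y)=\tr_FF(Y)=\dim W'_x.$$
Over an algebraic closure of $\cR$, all irreducible components of $S$ have this dimension, so they are components of $W'_x$. The connected group $G^0$ preserves $W'$, hence $W'_x$, hence each component of $W'_x$. Therefore $gY\in S$ for all $g\in G^0(\kk)$.

The polynomial $Y'\mapsto P(Y'y)$ has coefficients in $F(y)$, and it vanishes at $Y$ because $Yy=\xi$. It thus vanishes on $S$. This gives $P(g\xi)=P(gYy)=0$ in $\cR$, hence in $\CC$, for all $g\in G^0(\kk)$. These points are Zariski dense in $G^0$, which completes the proof.
\end{proof}

\subsection{The lifting theorem}\label{sec:lift}

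\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By Proposition~\ref{prop:conv}, the series $f$ converges near $\bm0$ and has its coefficients in some field $K$. Put $\xi=f(\al)$, so that $\xi=A_kf(\al_k)$ for large $k$. Let $(\lambda_k)$ be the gauge of Lemma~\ref{lem:gauge}. By \eqref{eq:liou}, \eqref{eq:hA} and \eqref{eq:gauge}, we have $\log\|A_k\|=O(\lambda_k)$. If $r$ is a Taylor polynomial of $f$ of sufficiently high order, then
$$\|\xi-A_kr(\al_k)\|=\|A_k(f-r)(\al_k)\|=O(e^{-\lambda_k}).$$
So Theorem~\ref{thm:gal} applies to $\xi$.

Let $\tau$ be an indeterminate. For $v\in\CC^m$, let $\mathfrak a(v)$ be the kernel of the map $\kk[X]\to\CC[\tau]$ given by $X\mapsto\tau v$. It is a prime ideal, generated by the homogeneous relations satisfied by $v$. Let $\cV$ be the cone defined by $\mathfrak a(\xi)$. By Theorem~\ref{thm:gal}, it is stable under $G^0$. Put
$$t=\dim\cV,\qquad t'=\tr_{\kk(\z)}\kk(\z)(\tau f).$$

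\emph{Step 1: we have $t'\le t$.}
Let $Z\subseteq\Aff^n\times\Aff^m$ be the Zariski closure of the constructible set
$$Z_0=\{(x,Y^{-1}v):(x,Y)\in W,\ v\in\cV\}.$$
By Lemma~\ref{lem:tors}, the fibre of $Z_0$ over $\al_k$ is $A_k^{-1}G\cV$ for large $k$. Since $G^0\cV=\cV$, this fibre has dimension $t$. As the $\al_k$ are dense, every component of $Z$ which dominates $\Aff^n$ has dimension at most $n+t$.

The ideal of $Z$ is homogeneous in $X$. If $Q$ is a homogeneous element of this ideal, then $Q(\al_k,f(\al_k))=0$ for large $k$, because $f(\al_k)=A_k^{-1}\xi$. Lemma~\ref{lem:van} gives $Q(\z,f(\z))=0$. Hence the point $(\z,\tau f)$ lies on $Z$, necessarily on a component which dominates $\Aff^n$. This proves that $n+t'\le n+t$.

\emph{Step 2: lifting at a point of the orbit.}
Let $L$ be the algebraic closure of $\kk(\z)$ in $\kk(\z)(f)$. It is a finite extension of $\kk(\z)$. The integral closure $R$ of $\kk[\z]$ in $L$ is a finite $\kk[\z]$-module. It consists of convergent power series, because the ring $\CC\{\z\}$ is integrally closed.

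The field $\Frac\kk[[\z]]$ is separable over $\kk(\z)$, since the derivations $\partial/\partial z_i$ extend to it. So $\kk(\z)(f)$ is a regular extension of $L$, and the same holds for $L(\tau f)$. Let $\mathfrak P\subset R[X]$ be the kernel of $X\mapsto\tau f$, a homogeneous prime ideal. The generic fibre of
$$\Spec(R[X]/\mathfrak P)\longrightarrow\Spec R$$
is then geometrically integral of dimension $t'$. Both properties extend to the fibres over a dense open set \cite[9.2.6 and 9.7.7]{EGA}. As $R$ is finite over $\kk[\z]$, we may take this set to be $\{q\ne0\}$, with $q\in\kk[\z]$ nonzero.

Choose $k$ with $q(\al_k)\neq0$, so large that $f$ and the elements of $R$ converge on a polydisk centred at $\bm0$ and containing $\al_k$ in its interior. Evaluation at $\al_k$ maps $R$ to $\kk$. It maps $\mathfrak P$ onto a homogeneous prime ideal of $\kk[X]$ of dimension $t'$, contained in $\mathfrak a(f(\al_k))$. The latter ideal has dimension $t$, since $f(\al_k)=A_k^{-1}\xi$. Together with Step 1, this shows that $t=t'$ and that the two ideals are equal.

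\emph{Step 3: conclusion.}
Part (1) is the equality $t=t'$ for the solution $(f,1)$ of the system with matrix $\Diag(A,1)$.

Now let $P$ be as in (2). Then $P(A_kX)\in\mathfrak a(f(\al_k))$. By Step 2, we have $P(A_kX)=Q_1(\al_k,X)$ for some homogeneous $Q_1\in\mathfrak P$. Put
$$Q(\z,X)=Q_1\big(\varphi^k(\z),\,A(\varphi^{k-1}(\z))^{-1}\cdots A(\z)^{-1}X\big).$$
Since $\al$ is regular, the coefficients of $Q$ are algebraic functions analytic at $\al$, and $Q(\al,X)=P(X)$. Moreover,
$$Q(\z,f(\z))=Q_1\big(\varphi^k(\z),f(\varphi^k(\z))\big)=0,$$
both near $\al$ and near $\bm0$. This proves (2).

Under the hypothesis of (3), we have $R=\kk[\z]$. The coefficients of $Q$ are then rational functions defined at $\al$. It suffices to multiply $Q$ by a common denominator whose value at $\al$ is $1$.
\end{proof}

\subsection{The dichotomy}
From now on, the ground field is $\A$.

\begin{proof}[Proof of Theorem~\ref{thm:dic}]
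Let $\sigma$ be the substitution $g\mapsto g\circ\varphi$ on $\A[[\z]]$. It is injective. Indeed, $\varphi$ is dominant, so its Jacobian determinant is nonzero. By the chain rule, the kernel of $\sigma$ is stable under partial derivatives, and it therefore has no nonzero element of least order. We extend $\sigma$ to the fraction field.

Put $F=\A(\z)$ and $E=F(f)$, and let $L$ be the algebraic closure of $F$ in $E$. It is finite over $F$. The system shows that $\sigma E\subseteq E$ and $E=F\cdot\sigma E$. In particular $\sigma L\subseteq L$. The extension $\sigma E/\sigma L$ is regular, and $F\cdot\sigma L$ is algebraic over $\sigma L$. Hence $E$ is regular over $F\cdot\sigma L$, which forces $L=F\cdot\sigma L$. Comparing degrees over $F$, we obtain
\begin{equation}\label{eq:tens}
L\simeq F\otimes_{\sigma F}\sigma L.
\end{equation}

Identify $F$ with the function field of $U$, so that $\sigma=\psi^*$. Let $\pi:U'\to U$ be the normalization of $U$ in $L$, and let $B$ be its branch locus. By the Zariski--Nagata purity theorem, $B$ is empty or a hypersurface. By \eqref{eq:tens}, the cover $\pi$ is the normalization of its own pull-back by $\psi$. This pull-back is \'etale outside $\psi^{-1}(B)$, so $B\subseteq\psi^{-1}(B)$. Outside $\Crit(\psi)$, the pull-back is already normal and its branch locus is $\psi^{-1}(B)$. So $\psi^{-1}(B)\subseteq B\cup\Crit(\psi)$. As there is no exceptional hypersurface, $B$ is empty and $\pi$ is \'etale.

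If $U$ is simply connected, then $L=F$. If $U=\Gm^n$, then $\pi$ is dominated by the $N$-th power map for some $N$. By Kummer theory, $L$ is generated by elements $g$ with $g^N=\z^\nu$, where $\nu\in\Z^n$. Since $g\in\Frac\A[[\z]]$, its $z_i$-adic valuations show that $\nu\in N\Z^n$. Again $L=F$.
\end{proof}

\section{Applications and counterexamples}

\subsection{Monomial maps and H\'enon maps}

\begin{proof}[Proof of Corollary~\ref{coro:ex}]
(1) We write $\varphi(\z)_i=\prod_jz_j^{t_{ij}}$ and $T=(t_{ij})$, as in \cite{AF}; the convention of \cite{Bre} is the transposed one. The hypotheses are as follows. The matrix $T$ has nonnegative integer entries, is nonsingular, and has no root of unity as an eigenvalue. It has a positive eigenvector for its spectral radius $\rho$. The point $\al$ lies in $(\A^*)^n$, and $\al_k\to\bm0$. Finally, there is no nonzero $\mu\in\Z^n$ with $\al_k^\mu=1$ for all $k$ in an infinite arithmetic progression.

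Kronecker's theorem gives $\rho>1$, and the positive eigenvector shows that every row sum of $T^k$ is $\asymp\rho^k$. Hence the coordinates of some iterate of $\varphi$ lie in $\mm^2$. Also $h(\al_k)=O(\rho^k)$, and $-\log\|\al_k\|\gg\rho^k$ for large $k$. This gives conditions (1) and (2) of Definition~\ref{defi:admi}.

By Laurent's theorem \cite{Lau}, the Zariski closure of a subset of a finitely generated subgroup of $\Gm^n$ is a finite union of translates of subtori. We apply this to a sufficiently remote tail of the orbit. The finite map $\varphi$ permutes the components of its closure. If the orbit is not dense, there is thus a translate $C$ of a proper subtorus, containing some $\al_{k_0}$, with $\varphi^p(C)=C$ for some $p\geq1$. Choose a nonzero row vector $\mu\in\Z^n$ such that $\z^\mu$ is constant on $C$. Then $\mu'=\mu(T^p-I)$ is nonzero and $\z^{\mu'}=1$ on $C$. So $\al_k^{\mu'}=1$ for all $k\in k_0+p\N$, a contradiction. Hence $(\varphi,\al)$ is admissible.

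The map $\varphi$ is \'etale on $\Gm^n$. An exceptional hypersurface would be defined by a squarefree Laurent polynomial $b$, with at least two terms, such that $b\circ\varphi$ is $b$ times a unit. Then $T$ would permute the finite set of differences of exponents of $b$, and would have a root of unity as an eigenvalue. So Theorem~\ref{thm:dic} applies.

(2) With $d=\deg p$, the map is
$$\varphi(z_1,z_2)=\frac{(z_2^{d-1},\,z_2^d)}{z_2^d\,p(1/z_2)-az_1z_2^{d-1}}.$$
The denominator does not vanish at $\bm0$, and the Jacobian matrix there is nilpotent. The formula shows that the orbit stays off the line $z_2=0$, that $-\log\|\al_k\|\gg d^k$ for large $k$, and that $h(\al_k)=O(d^k)$. A H\'enon map leaves no algebraic curve invariant \cite[Proposition~4.2]{BS}. Hence the orbit, which is infinite, is Zariski dense. For the same reason, the H\'enon map has no exceptional hypersurface in $\Aff^2$. Since $\Aff^2$ is simply connected, Theorem~\ref{thm:dic} applies.
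\end{proof}

\subsection{Nonlinear recurrent sequences}

\begin{proof}[Proof of Corollary~\ref{coro:rec}]
Fix $s\ge1$. Let $b(\z)$ be the column with entries $z_1^{-1},\ldots,z_1^{-s}$, and put
$$\varphi(\z)=(z_2,\ldots,z_n,R(\z)),\qquad A=\begin{pmatrix}I_s&b\\0&1\end{pmatrix},\qquad r=\begin{pmatrix}0\\1\end{pmatrix}.$$
The last column of $A_k$ is $A_kr=(\sigma_k,1)$, where $\sigma_k=\sum_{j<k}b(\al_j)$. The sequence $\lambda_k=\max(1,\log|u_k|)$ is a gauge. The recurrence gives $\lambda_{k+1}=O(\lambda_k)$, so $h(\al_k)=O(\lambda_k)$. The limit $\sigma_\infty$ of $(\sigma_k)$ satisfies $\|\sigma_\infty-\sigma_k\|=O(e^{-\lambda_k})$. Thus Theorem~\ref{thm:gal} applies to $\xi=(\sigma_\infty,1)$.

We view $W$ as a subvariety of $\Aff^n\times\mathbb G_a^s$. Then $G$ is an algebraic subgroup of $\mathbb G_a^s$, that is, a vector subspace, and it acts by translations. If $G=\mathbb G_a^s$, the coordinates of $\sigma_\infty$ are algebraically independent.

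Otherwise, some nonzero linear form $\Lambda$ vanishes on $G$. By Lemma~\ref{lem:tors}, it is constant on $W_{\al_k}$ for large $k$. Let $C$ be an irreducible component of the closure of the projection of $W$ to $\Aff^n$. The $\al_k$ which lie in $C$, with $k$ large, are dense in $C$. By constructibility, $\Lambda$ is constant on the geometric generic fibre of $W$ over $C$. Its value there is Galois invariant, so it is a rational function $p/q$ on $C$. Multiply $p$ and $q$ by a polynomial which is not identically zero on $C$, but which vanishes on the projections of the components of $W$ that do not dominate $C$. Then $q\Lambda-p$ vanishes on $W$. This is \eqref{eq:tel}, with $\ell(t)=\Lambda(t,\ldots,t^s)$.

We turn to the Markov numbers. The points $\al_k$ lie on the irreducible surface
$$S:\ z_1^2+z_2^2+z_3^2=3z_1z_2z_3,$$
which is smooth outside $\bm0$, and $\varphi$ is an automorphism of $S$. We have $2u_{k+1}u_{k+2}\le u_{k+3}\le3u_{k+1}u_{k+2}$. Hence $\log u_k=c\beta^k+O(1)$, where $c>0$ and $\beta$ is the golden ratio, and the growth hypothesis holds. Since $\beta$ is irrational, every nonzero polynomial in $(u_k,u_{k+1})$ has a dominant term as $k\to\infty$. So every curve in $S$ contains only finitely many $\al_k$.

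If \eqref{eq:tel} held, the rational function $g=p/q$ on $S$ would thus satisfy
$$g\circ\varphi-g=\ell(1/z_1).$$
The poles of the right side are the two lines $D_\pm$ parametrized by $(0,t,\pm it)$. For $j\ge1$, the first coordinate of $\varphi^j(0,t,\pm it)$ is a nonconstant polynomial in $t$, the successive degrees being the Fibonacci numbers. Therefore the curves $D_j=\varphi^j(D_+)$, $j\in\Z$, are distinct, and $D_0$ is the only one which is a pole of $\ell(1/z_1)$. In particular, $g$ has a pole along $D_0$ or $D_1$. Let $j_1\le j_2$ be the extreme indices $j$ for which $g$ has a pole along $D_j$. Then $g\circ\varphi-g$ has poles along both $D_{j_1-1}$ and $D_{j_2}$, a contradiction.
\end{proof}

\subsection{Sharpness of the hypotheses}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $e\ge1/\varepsilon$ be an integer, and put
$$\varphi(z_1,z_2)=(z_1^{2^e},z_2^{2^{e+1}}),\qquad\al=(\tfrac12,\tfrac12),\qquad g(z)=\sum_{j\ge0}z^{2^j}.$$
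The vector $f=(g(z_1),g(z_2),1)$ solves a $\varphi$-Mahler system with a unipotent polynomial matrix, so $\al$ is regular. We have
$$-\log\|\al_k\|=2^{ek}\log2,\qquad h(\al_k)=2^{(e+1)k}\log2,$$
so the weakened height condition holds. The ratio of the logarithms of the two coordinates of $\al_k$ tends to infinity. Hence every nonzero polynomial has a dominant term along the orbit, and the orbit is Zariski dense. Since $g$ is transcendental, $g(z_1)$ and $g(z_2)$ are algebraically independent over $\A(z_1,z_2)$. But their values at $\al$ are equal. This contradicts parts (1) and (2) of Theorem~\ref{thm:lift}.

For the second assertion, take $\varphi(z)=z^2/(1-2z^2)$ and $\alpha=1/3$. The numbers $1/\alpha_k$ are the integers $3,7,47,\ldots$, so the pair is admissible. The series $g(z)=\sqrt{1-4z^2}$ satisfies $g(z)=(1-2z^2)\,g(\varphi(z))$. Thus $(g,1)$ solves a diagonal system for which $\alpha$ is regular. The numbers $g(\alpha)=\sqrt5/3$ and $1$ are linearly dependent over $\A$, whereas $g$ and $1$ are linearly independent over $\A(z)$.
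\end{proof}

\end{document}
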